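# Multicommodity $\ell_{q,p}$ flows from $\widetilde O\big(k(p+\sqrt{p/(q-1)})\big)$ minimum-cost flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic high-accuracy algorithm for $\ell_{q,p}$-norm $k$-commodity flow on directed or undirected graphs. It uses $\widetilde O(k(p+\sqrt{p/(q-1)}))$ single-commodity minimum-cost flow computations. Earlier almost-linear-time algorithms depend exponentially on $1/(q-1)$. As a consequence, $\widetilde O(k/\varepsilon)$ minimum-cost flows suffice for concurrent and maximum multicommodity flow. We also show that our query bound is optimal, up to logarithmic factors, for deterministic algorithms that access each commodity through a convex minimization oracle.

## 1. Prior work and results

For $X\in\mathbb R^{m\times k}$ put
$$\|X\|_{q,p}=\Big(\sum_e\Big(\sum_j|X_{ej}|^q\Big)^p\Big)^{1/(pq)},\qquad \|X\|_{q,\infty}=\max_e\Big(\sum_j|X_{ej}|^q\Big)^{1/q}.$$
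We are given a graph with $m$ edges, weights $W=\mathrm{diag}(w)$, and demands $d_1,\dots,d_k$. The *$\ell_{q,p}$ flow problem* is to minimize $\|WF\|_{q,p}^{pq}$ over matrices $F$ whose $j$th column routes $d_j$. On directed graphs we require $F\ge0$. Minimizing $\|WF\|_{1,\infty}$ is the concurrent flow problem.

We assume that there are no isolated vertices, that the demands are routable and integral with entries of magnitude at most $U$, and that $w_e\in\{0\}\cup[1/U,U]$.

### Best previous results

- Chen and Ye [CY24] solve the undirected problem for $1<q\le2\le p$ in randomized time
$$p^2\Big(\frac1{q-1}\Big)^{1/(q-1)}k^2m^{1+o(1)}\log\frac1\varepsilon .$$
They assume $1/(q-1)=O(1)$ and $p,\log(1/\varepsilon)\le\mathrm{polylog}\,m$. They ask for better dependence on $k$ and on $q$.
- Chen, Graur and Sidford [CGS25] reduce $k^2$ to $k$, and allow directed graphs and additional convex costs. They use the same iterative refinement, whose constant is exponential in $1/(q-1)$. Taking $1/(q-1)=p=\Theta(\sqrt{\log m})$, they solve concurrent and maximum multicommodity flow with $km^{o(1)}/\varepsilon$ single-commodity optimizations. They ask whether $\widetilde O(k/\varepsilon)$ suffice, and what the optimal query complexity is.
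- With only polylogarithmic overhead, the best reductions use $\widetilde O(k/\varepsilon^2)$ minimum-cost flows. See [Rad97, GK96] for concurrent flow and Kolmogorov [Kol26] for maximum multicommodity flow. For undirected concurrent flow, Sherman [She17] obtains time $\widetilde O(mk/\varepsilon)$ directly.

### New results

Write
$$\mu=q-1,\qquad \kappa=p+\sqrt{p/\mu}.$$
Throughout, $0<\varepsilon<1$, and $\widetilde O$ hides a fixed power of $\log(mkpU/(\mu\varepsilon))$. When $q=1$, it hides a fixed power of $\log(mkU/\varepsilon)$.

**Theorem 1.** Let $1<q\le2\le p<\infty$. On a directed or undirected graph, a deterministic algorithm finds a flow that routes the demands exactly and satisfies $\|WF\|_{q,p}^{pq}\le(1+\varepsilon)\mathrm{OPT}$. It solves $\widetilde O(k\kappa)$ minimum-cost flow problems, each with $\widetilde O(m)$ arcs and $\widetilde O(1)$-bit integer data. Its total time is
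$$\widetilde O\Big(k\,m^{1+o(1)}\Big(p+\sqrt{\tfrac{p}{q-1}}\Big)\Big).$$

The exponential dependence on $1/(q-1)$ thus becomes a square root, and the dependence on both $p$ and $k$ is linear. The time remains $km^{1+o(1)}$ whenever $p$ and $1/(q-1)$ are $m^{o(1)}$. By comparison, $(1/\mu)^{1/\mu}$ is superpolynomial already at $\mu=1/\log m$.

For constant $p$ and $q$, [CGS25] is already almost linear, so the gain lies in the dependence on these two parameters. Our extra powers of $\log(1/\varepsilon)$ are absorbed by $m^{o(1)}$ in the accuracy range of [CY24].

**Corollary 2.**

(a) For $2\le p\le\infty$, a $(1+\varepsilon)$-approximate minimizer of $\|WF\|_{1,p}$ can be found with $\widetilde O(k\min\{\sqrt{p/\varepsilon},1/\varepsilon\})$ minimum-cost flows. In particular, $\widetilde O(k/\varepsilon)$ suffice for concurrent flow.

(b) For $k$ source–sink pairs, with capacities and rewards in $\{1,\dots,U\}$, a $(1-\varepsilon)$-approximate maximum weighted multicommodity flow can be found with $\widetilde O(k/\varepsilon)$ minimum-cost flows.

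Both statements follow from a result in the block-oracle setting of [CGS25]. Column $X^j$ ranges over a nonempty compact convex *block* $\mathcal X_j\subseteq[0,H]^m$, where $H\ge1$, and has a continuous convex cost $\psi_j$. A *query of accuracy $\delta$* specifies $j$ and convex functions $C_e:[0,H]\to\mathbb R$. It returns a point of $\mathcal X_j$ minimizing $\psi_j(x)+\sum_eC_e(x_e)$ to additive error $\delta$. Put
$$\psi(X)=\sum_j\psi_j(X^j),\qquad \mathcal E(X)=\psi(X)+\tfrac1p\|X\|_{q,p}^{pq}.$$

**Theorem 3.** Let $1<q\le2\le p<\infty$, and suppose a minimizer $Z$ of $\mathcal E$ has $\|Z\|_{q,p}^{pq}\le H$. With $\ell=\Theta(\log(mkpH/(\mu\varepsilon)))$, a deterministic algorithm finds a feasible $\bar X$ with $\mathcal E(\bar X)\le\mathcal E(Z)+\varepsilon$ using
$$O\big(k(p\,\ell^3+\sqrt{p/\mu}\;\ell^{3/2})\big)$$
queries of accuracy $e^{-O(\ell)}$.

**Theorem 4.** Let $1\le q\le2\le p\le\infty$, $k\ge2$, $\psi=0$ and $H=2$, and let $N\ge1$ be an integer. Allow each query to return an exact minimizer, over one block, of any convex function $\mathbb R^m\to\mathbb R$. A deterministic algorithm that always finds a feasible $(1+\varepsilon)$-approximate minimizer of $\|X\|_{q,p}$ needs at least $N\lfloor k/2\rfloor$ queries in each of these cases:

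(a) $q>1$, $p<\infty$, $N\le\frac1{32}\sqrt{p/\mu}$, $m\ge3kN$, and $\varepsilon\le10^{-5}/(kpN^3)$;

(b) $N\le p/(200\ln m)$, $m\ge10^5kN^5$, and $\varepsilon\le1/(50N)$.

Every block must also be queried at least once. Hence, when $m$ and $1/\varepsilon$ are sufficiently large polynomials in $k\kappa$, the deterministic query complexity is $\widetilde\Theta(k\kappa)$. For $\ell_{1,\infty}$, with $m$ a sufficiently large polynomial in $k/\varepsilon$, it is $\widetilde\Theta(k/\varepsilon)$. These lower bounds concern general convex blocks and do not rule out other uses of graph structure.

### Ideas and credit

We use a primal–dual iteration with extrapolation, as in [CP11]. The primal regularizer is weighted by the current dual prices. This is Sherman's area-convexity idea [She17], also used in [CGS25], and used for linear convergence on regularized box-simplex games in [JJST22].

The obstacle is that many commodities may overload one edge in the same round. We control this with a single sweep through the commodities, using a penalty analyzed as in online load balancing [AAFPW97]. The penalty is negligible at ordinary loads, and at large loads it pays for all error terms. No coupled multicommodity subproblem has to be solved.

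## 2. The algorithm for Theorem 3

Let $C_0$ be a sufficiently large absolute constant. Set
$$\ell=C_0\ln\frac{2mkpH}{\mu\varepsilon},\qquad \beta=\min\Big\{\frac1{2\ell},\sqrt{\mu p\ell}\Big\},\qquad \theta=\frac{10^{-8}\beta}{p\ell},$$
$$\rho=1-\theta,\qquad \eta=e^{-\ell}/k,\qquad \delta=\eta^3/H^2,\qquad T=\lfloor \ell/(2\theta)\rfloor .$$
Then $T=O(p\ell^3+\sqrt{p/\mu}\,\ell^{3/2})$. Put $K=mkH/\theta$. Since $1/\theta=O(p\ell^2/\mu)$, for any fixed $C$ a large enough $C_0$ ensures
$$K^Ce^{-\ell/16}\le\varepsilon. \tag{1}$$

**Loads and regularizer.** Define $\varphi$ on $[0,H]$ by $\varphi(0)=\varphi'(0)=0$ and $\varphi''(a)=\beta\max\{a,\eta\}^{q-2}$. For a row $x\in[0,H]^k$ let
$$s(x)=\sum_jx_j^q,\qquad \phi(x)=\sum_j\varphi(x_j),\qquad u(x)=s(x)-\phi(x).$$
Let $g(a)=|a|^p/p$. The Bregman divergences of $\phi$ and $g$ are
$$D(x,x')=\phi(x)-\phi(x')-\langle\nabla\phi(x'),x-x'\rangle,\qquad G(a,b)=g(a)-g(b)-g'(b)(a-b).$$

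**Penalty.** Let $\chi(v)=e^v$ for $v\le0$ and $\chi(v)=(1+v/p)^p$ for $v\ge0$. For $\sigma>0$ define
$$\Phi_\sigma(L)=\sigma^p\,\chi\Big(\frac{L}{100\sigma}-\ell\Big).$$
This function is convex and increasing, with $\Phi_\sigma(0)=e^{-\ell}\sigma^p$ and $\Phi_\sigma'\le\Phi_\sigma/(100\sigma)$.

**Convention.** We suppress the row index $e$, and $\sum_e$ sums a row quantity over all rows. Thus $x_t$ is a row of the iterate $X_t$. We write $s_t=s(x_t)$, $\phi_t=\phi(x_t)$, $u_t=u(x_t)$ and $\xi_t=u_t-u_{t-1}$.

**Algorithm.** Start with $X_{-1}=X_0=0$, which need not be feasible, and with $\sigma_0=y_0=1$ in every row. For $t=1,\dots,T$:

1. In every row set
$$\sigma_t=\rho\sigma_{t-1}+\theta(s_{t-1}+\rho\xi_{t-1}),\qquad y_t=\sigma_t^{p-1},\qquad \Psi_t=\Phi_{\sigma_t}+\Phi_{\sigma_{t-1}}. \tag{2}$$
2. For $j=1,\dots,k$ in order, obtain column $X_t^j$ from a query of accuracy $\delta$ with row costs
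$$C_e(a)=y_t\big(a^q+\varphi(a)\big)-y_{t-1}\varphi'(x_{t-1,j})\,a+\Psi_t(L_{j-1}+a^q),\qquad L_{j-1}=\sum_{i<j}x_{t,i}^q. \tag{3}$$

Return $\bar X=\sum_{t=1}^{T-1}\lambda_tX_t$, where $\lambda_t=\theta\rho^{T-1-t}/(1-\rho^{T-1})$.

Lemma 8 shows that $\sigma_t>0$, so the costs (3) are well defined and convex. The output is feasible, and there are $kT$ queries.

## 3. Inequalities for a single row

Expanding the definition of $G$ gives
$$(g'(b)-g'(\sigma))(a-b)=G(a,\sigma)-G(a,b)-G(b,\sigma). \tag{4}$$
Subtract the case $a=\sigma$ from the case $a=\sigma\pm\omega$. Using $G\ge0$ and Taylor's theorem, we get for $\sigma,\omega\ge0$
$$|g'(b)-g'(\sigma)|\,\omega\le G(\sigma,b)+\tfrac p2(\sigma+\omega)^{p-2}\omega^2. \tag{5}$$

**Lemma 5.** The function $a^q-(\theta/\rho)\varphi(a)$ is convex, and $0\le\phi,u\le s$. Let $v\in\{s,\phi,u\}$, $\Delta=v(x)-v(x')$ and $M=\max\{s(x),s(x')\}$. Then
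$$|\Delta|\le M,\qquad \Delta^2\le\frac8\beta(2M+e^{-\ell})\,D(x,x').$$

*Proof.* Convexity follows from $\theta\beta/\rho\le\mu$.

For $a\le\eta$ we have $\varphi'(a)=\beta a\eta^{q-2}\le\beta a^\mu$. For $a>\eta$ we have $\varphi'(a)\le\beta a^\mu(1+\ln(a/\eta))\le2\ell\beta a^\mu$. So $0\le\varphi'(a)\le a^\mu$, and the $j$th partial derivative of $v$ lies in $[0,2x_j^\mu]$. Since $v(0)=0$, this gives $0\le\phi,u\le s$ and $|\Delta|\le M$.

Put $b_j=\max\{x_j,x'_j,\eta\}$. Then
$$|\Delta|\le2\sum_jb_j^{q-1}|x_j-x_j'|,\qquad D(x,x')\ge\frac\beta2\sum_jb_j^{q-2}(x_j-x'_j)^2 .$$
Apply Cauchy–Schwarz and $\sum_jb_j^q\le2M+e^{-\ell}$. ∎

**Lemma 6.** For $L,b\ge0$,
$$\Phi_\sigma(L+b)\le\tfrac32\Phi_\sigma(L)+\tfrac1{50}G(b,\sigma).$$

*Proof.* Put $v=L/(100\sigma)-\ell$ and $a=b/(100\sigma)$. We have $(\ln\chi)'(v)=p/(p+\max\{v,0\})$. So if $a\le1/3$ or $v\ge3pa$, then $\chi(v+a)\le e^{1/3}\chi(v)\le\frac32\chi(v)$.

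Otherwise $\chi(v+a)\le(1+3a+a/p)^p\le(7a)^p$, so
$$\Phi_\sigma(L+b)\le(0.07b)^p\le0.01\,b^p/p.$$
In this case $\sigma<0.03b$, and therefore $G(b,\sigma)\ge b^p/p-\sigma^{p-1}b\ge0.9\,b^p/p$. ∎

The next lemma bounds every primal–dual cross term. It needs no bound on the loads.

**Lemma 7.** Let $\Delta,M$ be as in Lemma 5. If $\sigma\ge e^{-\ell}$, $0\le\sigma'\le\sigma+2\theta M$ and $b\ge0$, then
$$8\,|g'(b)-g'(\sigma')|\,|\Delta|\le\frac{G(\sigma',b)}\theta+g'(\sigma)D(x,x')+\Phi_\sigma(M).$$

*Proof.* Put $\tau=\sigma+10\theta M$. By (5) at $\sigma'$ with $\omega=8\theta|\Delta|$, the left side is at most
$$G(\sigma',b)/\theta+32\theta p\,\tau^{p-2}\Delta^2.$$

If $M\le200\ell\sigma$, then $\tau^{p-2}\le2\sigma^{p-2}$, and Lemma 5 gives $\Delta^2\le3208\,\ell\sigma D(x,x')/\beta$. Since $\theta p\ell/\beta=10^{-8}$, the last term is at most $\sigma^{p-1}D(x,x')$.

If $M>200\ell\sigma$, then
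$$\Phi_\sigma(M)\ge\Big(\sigma+\frac M{200p}\Big)^p\ge\Big(\tau+\frac M{400p}\Big)^p\ge\frac{p(p-1)}2\,\tau^{p-2}\frac{M^2}{(400p)^2}\ge32\theta p\,\tau^{p-2}\Delta^2.\qquad∎$$

## 4. Proof of Theorem 3

Let $\bar s_t=\sum_{i=1}^t\theta\rho^{t-i}s_i$, and define $\bar u_t$ likewise. Empty sums are zero.

**Lemma 8.** For $1\le t\le T$,
$$e^{-\ell}\le\rho^t+\rho\bar s_{t-1}\le\sigma_t\le\sigma_{t-1}+2\theta s_{t-1}.$$

*Proof.* Unrolling (2) gives $\sigma_t=\rho^t+\bar s_{t-1}+\rho(\bar u_{t-1}-\bar u_{t-2})$. Since $\rho\bar u_{t-2}\le\bar u_{t-1}\le\bar s_{t-1}$, the last term is at least $-\theta\bar s_{t-1}$. Also $\rho^t\ge e^{-2\theta T}\ge e^{-\ell}$. The upper bound follows from $\xi_{t-1}\le s_{t-1}$. ∎

Let $z$ be the corresponding row of $Z$. Put $s^*=s(z)$, $\phi^*=\phi(z)$ and $y^*=g'(s^*)$, and note that $(s^*)^p\le H$. Define
$$\mathrm{gap}_t=\psi(X_t)-\psi(Z)+\sum_ey^*(s_t-s^*)\qquad(t\ge1).$$
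By convexity, $\mathrm{gap}_t$ is at least the directional derivative of $\mathcal E$ at $Z$ towards $X_t$. Hence $\mathrm{gap}_t\ge0$.

We use the signed quantities $\pi_t=y^*-y_t$ and $c_t=\pi_t(\phi^*-\phi_t)$, and the nonnegative quantities
$$d_t=D(z,x_t),\qquad n_t=D(x_t,x_{t-1}),\qquad A_t=\Phi_{\sigma_t}(s_t),\qquad A'_t=\Phi_{\sigma_{t-1}}(s_t),$$
$$G_t=G(\sigma_t,s^*)/\theta,\qquad J_t=G(\sigma_{t-1},\sigma_t)/\theta,\qquad h_t=G(s^*,\sigma_t).$$

### Step 1: one sweep

We claim that
$$\mathrm{gap}_t\le\sum_e\Big[I_t-\frac{A_t+A_t'}2+\frac{h_t+h_{t-1}}{50}+e^{-\ell}(1+y_t+\sigma_t^p+\sigma_{t-1}^p)\Big], \tag{6}$$
where
$$I_t=\pi_t(s_t-s^*)+(y_t-y_{t-1})(\phi^*-\phi_t)-y_td_t/\rho+y_{t-1}d_{t-1}-y_{t-1}n_t .$$

Let $f$ be the objective of query $j$, including $\psi_j$. Let $f_0(v)=\sum_e(y_t/\rho)\varphi(v_e)$, with Bregman divergence $D_0$. By Lemma 5, $f-f_0$ is convex, and we have $\varphi''\le1/\eta$. Comparing $X_t^j$ with $X_t^j+\tau(Z^j-X_t^j)$ for $\tau\in(0,1]$ therefore gives
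$$-\delta\le\tau\big[f(Z^j)-f(X_t^j)-D_0(Z^j,X_t^j)\big]+\frac{\tau^2H^2}\eta\sum_ey_t .$$
With $\tau=\eta^2/H^2$ this becomes
$$f(X_t^j)+D_0(Z^j,X_t^j)\le f(Z^j)+\eta\sum_e(1+y_t).$$
Sum over $j$, add $\sum_ey^*(s_t-s^*)$, and use
$$\langle\nabla\phi(x_{t-1}),z-x_t\rangle=\phi^*-\phi_t-d_{t-1}+n_t.$$
The result is $\mathrm{gap}_t\le\sum_e[I_t+\Pi_t+e^{-\ell}(1+y_t)]$, where
$$\Pi_t=\sum_j\big[\Psi_t(L_{j-1}+z_j^q)-\Psi_t(L_{j-1})\big]-\big[\Psi_t(s_t)-\Psi_t(0)\big].$$
By convexity, the $j$th increment can only grow when its base point $L_{j-1}$ is raised to $s_t+\sum_{i<j}z_i^q$. The raised increments telescope, so
$$\Pi_t\le\Psi_t(s_t+s^*)-2\Psi_t(s_t)+\Psi_t(0). \tag{7}$$
Applying Lemma 6 to both summands of $\Psi_t$ proves (6).

### Step 2: an exact identity

The definitions, the update (2), and identity (4) give, respectively,
$$(y_t-y_{t-1})(\phi^*-\phi_t)=c_{t-1}-c_t-(\pi_t+y_t-y_{t-1})(\phi_t-\phi_{t-1}),$$
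$$s_t-s^*-(\phi_t-\phi_{t-1})=\xi_t-\rho\xi_{t-1}+\frac{(\sigma_t-s^*)-\rho(\sigma_{t-1}-s^*)}\theta,$$
$$\pi_t\,\frac{(\sigma_t-s^*)-\rho(\sigma_{t-1}-s^*)}\theta=\rho G_{t-1}-G_t-\rho J_t-h_t .$$
Set $Q_t=G_t-\pi_t\xi_t+(c_t+y_td_t)/\rho$. Substituting these identities and $\pi_t\xi_{t-1}=\pi_{t-1}\xi_{t-1}-(y_t-y_{t-1})\xi_{t-1}$ yields
$$I_t=\rho Q_{t-1}-Q_t+\frac\theta\rho c_t-h_t-\rho J_t-y_{t-1}n_t+(y_t-y_{t-1})(\rho\xi_{t-1}-\phi_t+\phi_{t-1}). \tag{8}$$

### Step 3: a contracting potential

Let $B_0=0$, and $B_t=y_{t-1}n_t+A_{t-1}+A'_t$ for $t\ge1$. Apply Lemma 7 with $(x,x')=(x_t,x_{t-1})$, $\sigma=\sigma_{t-1}$ and $\sigma'\in\{\sigma_t,\sigma_{t-1}\}$. Its hypotheses hold by Lemma 8. We get
$$8|\pi_t\xi_t|\le G_t+B_t,\qquad 8|(y_{t+1}-y_t)\xi_t|\le J_{t+1}+B_t,\qquad 8|(y_t-y_{t-1})(\phi_t-\phi_{t-1})|\le J_t+B_t. \tag{9}$$
The first two bounds also hold at $t=0$, since $\xi_0=0$.

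Next apply Lemma 7 with $(x,x')=(z,x_t)$, $\sigma=\sigma'=\sigma_t$ and $b=s^*$. Lemma 6 gives $\Phi_{\sigma_t}(s_t+s^*)\le\frac32A_t+h_t/50$, so
$$|c_t|/\rho\le S_t/5,\qquad\text{where } S_t=G_t+y_td_t+A_t+h_t .$$
Define the potential
$$V_t=Q_t+B_t/4+(A_t+h_t)/2 .$$
The first bound in (9) gives
$$V_t\ge S_t/2-S_t/5=0.3\,S_t,\qquad\text{hence}\quad |c_t|/\rho\le\tfrac23V_t. \tag{10}$$

By (9), the last term of (8) is at most $(2J_t+B_{t-1}+B_t)/8$. Its $J_t$ part is absorbed by $-\rho J_t$. Moreover,
$$B_t/8-y_{t-1}n_t-A'_t/2\le-B_t/4+\tfrac38A_{t-1}.$$
Comparing the coefficients of $A$, $B$ and $h$ now gives
$$I_t-\frac{A_t+A'_t}2+\frac{h_t+h_{t-1}}{50}\le\rho V_{t-1}-V_t+\frac\theta\rho c_t\le\rho V_{t-1}-\big(1-\tfrac23\theta\big)V_t. \tag{11}$$

It remains to bound the last term of (6). Young's inequality gives $y^*\sigma_t\le\sigma_t^p/(2p)+2H$. Together with $\theta G_t\ge\sigma_t^p/p-y^*\sigma_t$ and (10), this yields
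$$\sigma_t^p\le2p\theta G_t+4pH\le V_t+4pH. \tag{12}$$
As $y_t\le1+\sigma_t^p$, the last term of (6) is at most $e^{-\ell}(2V_t+V_{t-1}+13pH)$.

Put $\mathcal V_t=\sum_eV_t$. Since $e^{-\ell}\le\theta/100$, (6) and (11) imply
$$\mathcal V_t+\mathrm{gap}_t\le(1-\theta/4)\mathcal V_{t-1}+14mpHe^{-\ell}.$$
Initially $G_0+h_0\le(1-y^*)(1-s^*)/\theta\le H/\theta$, $c_0+d_0=y^*\phi^*\le H$, and $A_0\le1$. So $V_0\le2H/\theta$, and
$$\mathcal V_t+\mathrm{gap}_t\le\frac{60mpH}\theta\,e^{-\theta t/4}\qquad(1\le t\le T). \tag{13}$$

### Step 4: the output

Write $a\lesssim b$ if $a\le K^{O(1)}b$, with an absolute exponent independent of $C_0$. Then $p,\ell,1/\beta,s_t,s^*\lesssim1$. By (12) and (13), also $\sigma_t^p,y_t\lesssim1$.

By (10) and (13), both $G(\sigma_t,s^*)$ and $y_td_t$ are $\lesssim e^{-\theta t/4}$. Inequality (5) with $\omega=e^{-\theta t/8}/p$, and Lemma 5 with $v=s$, now give respectively
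$$|\pi_t|\lesssim e^{-\theta t/8},\qquad y_t|s_t-s^*|\lesssim e^{-\theta t/8}. \tag{14}$$

Let $\hat s=\sum_t\lambda_ts_t$. Lemma 8 and $\rho^{T-1}\le\theta$ give $\hat s\le\sigma_T/\rho^2$, so $g'(\hat s)\le2y_T$. Since $2y_T+y^*\le3y_t+3|\pi_t|+2|\pi_T|$, (14) gives
$$G(\hat s,s^*)\le(g'(\hat s)-y^*)(\hat s-s^*)\le\sum_t\lambda_t(2y_T+y^*)|s_t-s^*|\lesssim\sum_t\lambda_te^{-\theta t/8}.$$
Finally, $\lambda_te^{-\theta t/8}\le2\theta e^{-\theta(T-1)/8}$. By convexity and (13),
$$\mathcal E(\bar X)-\mathcal E(Z)\le\sum_t\lambda_t\,\mathrm{gap}_t+\sum_eG(\hat s,s^*)\lesssim e^{-\ell/16}.$$
By (1), this is at most $\varepsilon$. ∎

## 5. From the oracle to flows

### Relative error

**Lemma 9.** Suppose $\psi=0$, $\mathcal X_j\subseteq[0,U]^m$, and $\nu=\min\|X\|_{q,p}\ge1/U$. Then $\widetilde O(k\kappa)$ queries give a feasible $X$ with $\|X\|_{q,p}^{pq}\le(1+\varepsilon)\nu^{pq}$.

*Proof.* Consider the scales $R_i=2^{i/(pq)}/(2U)$, from $i=0$ up to the first scale exceeding $mkU\ge\nu$. At scale $R$, run the algorithm on the blocks $\mathcal X_j/R$, with $H=4U^2$ and error $\varepsilon/(2p)$. Accept $R$ if the output $\bar X$ has $\|\bar X\|_{q,p}^{pq}\le2$. By Theorem 3, every $R\ge\nu$ is accepted. Declare $R_0<\nu$ rejected.

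Binary search, using $\widetilde O(1)$ runs, finds a rejected $R_{i-1}$ next to an accepted $R_i$. Rejection gives $R_i^{pq}<2\nu^{pq}$. Acceptance gives $(\nu/R_i)^{pq}\le2$, so Theorem 3 applies at scale $R_i$. Hence
$$\|R_i\bar X\|_{q,p}^{pq}\le\nu^{pq}+\tfrac\varepsilon2R_i^{pq}\le(1+\varepsilon)\nu^{pq}.\qquad∎$$

### Convex costs from linear costs

The following reduction is in the spirit of [HS90].

**Lemma 10.** Consider flows $0\le f\le N$ with integral demands and integral $N$, and suppose an integral feasible flow is given. Let the arc costs $C_e$ be convex and $\Lambda$-Lipschitz, with $\Lambda\ge1$, and put $b=\log(2mN\Lambda/\delta)$. Then $O(b)$ minimum-cost flow computations minimize $\sum_eC_e(f_e)$ to additive error $\delta$. Each replaces every arc by $O(b)$ parallel arcs with $O(b)$-bit integer data. The costs need only be evaluated to absolute error $2^{-O(b)}$.

*Proof.* Let $h$ be a power of two that is a small constant multiple of $\delta/(m(\Lambda+N))$. Maintain a feasible $f\in h\mathbb Z^m$. Let $\hat C_e\ge C_e$ be the piecewise-linear interpolant of $C_e$ at $0$, $N$, $f_e$, and the points $f_e\pm2^ih$ ($i\ge0$) that lie in $[0,N]$.

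For every $a\in[0,N]$,
$$\hat C_e\big(\tfrac{f_e+a}2\big)\le\tfrac12\big(C_e(f_e)+C_e(a)\big)+\Lambda h.$$
If $|a-f_e|\ge h$, some breakpoint lies between the midpoint and $a$, and convexity gives the bound. Otherwise the Lipschitz condition gives it.

Represent each linear piece by a parallel arc, with its slope rounded to a multiple of $h$. One minimum-cost flow then minimizes $\sum_e\hat C_e$ to error $2mNh$, with a solution in $h\mathbb Z^m$. Compare this solution with the midpoint of $f$ and an optimal flow. The optimality gap halves, up to an additive $m(\Lambda+2N)h$. The initial gap is at most $mN\Lambda$, so $O(b)$ rounds suffice. ∎

### Proof of Theorem 1

**The blocks.** Replace an undirected edge $\{a,b\}$ by an arc $a'\to b'$ of weight $w_e$ between new vertices, together with weight-zero arcs $a\to a'$, $b\to a'$, $b'\to a$ and $b'\to b$. This preserves the optimum, so assume the graph is directed.

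Removing cycles does not increase the objective. We may therefore take $N=\max_j\|d_j\|_1$ and
$$\mathcal X_j=\{Wf: f\text{ routes }d_j,\ 0\le f\le N\}.$$
For each commodity, compute a minimum-cost flow with cost $1$ on positive-weight arcs and cost $0$ elsewhere. If all these flows have cost zero, we are done. Otherwise integrality gives $\nu\ge1/(mU)$, and Lemma 9 applies with $U$ replaced by $\mathrm{poly}(m,U)$.

We answer the queries by Lemma 10 and keep the underlying flows. It remains to control the size of the numbers.

**Sizes.** Call a number *moderate* if its magnitude is at most $e^{O(\ell)}$. If the hypothesis of Theorem 3 holds, then (12) and (13) give $\sigma_t^p\le64mpH/\theta$. We reject any run that exceeds twice this bound. All terms of (3) other than $\Psi_t$ then have moderate values and slopes.

Replace $\Psi_t$ by its tangent line beyond the point where it reaches a moderate threshold $\Lambda_0$. This can only lower the cost. It makes the slopes moderate, because $\Psi_t'\le e^\ell\Psi_t$.

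We claim that, for a suitable $\Lambda_0$, the answers remain valid for the original queries whenever the hypothesis of Theorem 3 holds. Suppose the first $j-1$ answers of a sweep are valid. Compare them with $Z^1,\dots,Z^{j-1}$ as in (7). Lemma 6 shows that $\sum_e\Psi_t(L_{j-1})$ is moderate, and hence so is $\sum_e\Psi_t(L_{j-1}+s^*)$. Thus $Z^j$ has moderate cost in query $j$.

It follows that the truncated penalty of the $j$th answer has a moderate bound independent of $j$ and $\Lambda_0$. Choose $\Lambda_0$ above this bound. The truncated and true costs then agree at the answer, which proves the claim. In runs where the hypothesis fails, Lemma 9 uses only feasibility of the output.

**Precision.** Store the dyadic flows exactly, and regard (2) and (3) as exact functions of them. The recursion (2) is linear with coefficient $\rho<1$, and the truncated costs have moderate Lipschitz constants in their parameters. So $O(\ell)$-bit arithmetic supplies the evaluations needed by Lemma 10.

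The acceptance test has constant slack. Rounding the weights $\lambda_t$ to $O(\ell)$-bit nonnegative numbers summing to $1$ preserves exact feasibility, and its error is absorbed by rescaling $\varepsilon$.

**Time.** Each query takes $\widetilde O(1)$ minimum-cost flows and $\widetilde O(m)$ further time. By [BCK+23, Theorem 1.1], exact minimum-cost flow can be solved deterministically in time $m^{1+o(1)}\log U'\log C'$, where $U'$ bounds the integral demands and capacities and $C'$ bounds the integral costs. The theorem follows. ∎

### Proof of Corollary 2

(a) Take $q'=1+\varepsilon/\ln(3mk)$ and $p'=\min\{p,2\ln(3m)/\varepsilon\}$. The norms $\|\cdot\|_{1,p}$ and $\|\cdot\|_{q',p'}$ agree within a factor $(mk)^{q'-1}m^{1/p'-1/p}=1+O(\varepsilon)$. Apply Theorem 1, for which now $\kappa=\widetilde O(\sqrt{p'/\varepsilon})$.

(b) Let $w_e$ be the inverse capacity. Take $q',p'$ as in (a) for $p=\infty$, and put $r=p'q'$. Let $\mathrm{val}(X)$ be the total reward of the flow $W^{-1}X$, and let $v^*$ be the maximum of $\mathrm{val}(X)/\|X\|_{q',p'}$. Unless the optimum is zero, $1/m\le v^*\le mkU^2$.

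Take $\psi=-\mathrm{val}$. Optimizing along rays shows that a minimizer of $\mathcal E$ has norm $a=(v^*/q')^{1/(r-1)}$ and value
$$\mathcal E^*=-(1-1/r)v^*a\le-1/(4m^2).$$
Both $a$ and $a^r$ are at most $\mathrm{poly}(m,k,U)$. So Theorem 3 applies with polynomially bounded $H$ and arc bound $N$. Its queries are implemented as above, with a return arc from sink to source.

A flow with ratio $v$ has $\mathcal E\ge(v/v^*)^{r/(r-1)}\mathcal E^*\ge(v/v^*)\mathcal E^*$. Additive error $\varepsilon/(4m^2)$ therefore gives $v\ge(1-\varepsilon)v^*$. Scaling this flow to congestion $1$ gives a $(1-O(\varepsilon))$-approximation. ∎

## 6. Proof of Theorem 4

We use a resisting oracle. Part (a) adapts the chain constructions of [NY83, WS16].

Group the blocks into $\lfloor k/2\rfloor$ pairs. Each pair has its own $n$ coordinates and is zero elsewhere. A leftover block is $\{0\}$. By inserting dummy queries, turn each query to a pair into a *stage*: one query to its first block, followed by one to its second.

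In stage $i\le N$, the adversary chooses $P_i\in\mathbb R^n$ and answers the first query over $\mathrm{conv}(P_1,\dots,P_i)$. It then chooses $P'_i$ and answers the second over $\mathrm{conv}(P'_1,\dots,P'_i)$. With each answer it records a *certificate*: a subgradient of the query function that proves optimality over that polytope.

After stage $N$ it chooses $P_{N+1}$ and fixes the two blocks as
$$\mathrm{conv}(P_1,\dots,P_{N+1})\quad\text{and}\quad\mathrm{conv}(P'_1,\dots,P'_N).$$
In both constructions, $P_{i+1}-P_i$ and $P'_{i+1}-P'_i$ are orthogonal to the certificates of their own block from stages $1,\dots,i$. Hence every answer remains optimal over the final block.

Suppose the algorithm makes fewer than $N\lfloor k/2\rfloor$ queries. Then some pair has had fewer than $N$ stages. Let $x,x'$ be its output columns. Append a stage that queries the squared distances to $x$ and $x'$, and complete all pairs with dummy stages. The output is feasible, so these two answers are $x$ and $x'$ themselves. Therefore
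$$x\in\mathrm{conv}(P_1,\dots,P_N),\qquad x'\in\mathrm{conv}(P'_1,\dots,P'_N). \tag{15}$$

### Part (a)

Take $n=4N+1$ and $\gamma=1/(4p\sqrt{2N})$. Before answering the $l$th query to the pair, choose a unit vector $v_l$ orthogonal to $\mathbf 1$, to the earlier $v$'s, and to all earlier certificates of the pair. Set
$$P_i=\mathbf 1+\gamma\sum_{l\le\min\{2i-1,\,2N\}}v_l,\qquad P'_i=\mathbf 1-\gamma\sum_{l\le2i}v_l .$$
The required orthogonality holds, and all these points are within Euclidean distance $1/(4p)$ of $\mathbf 1$.

The pair contributes $\Gamma(x,x')=\sum_e\big((x_e^q+(x'_e)^q)/2\big)^p$ to $2^{-p}\|X\|_{q,p}^{pq}$. For $|a|\le1/(4p)$, Taylor's theorem gives
$$\Big(\frac{(1+a)^q+(1-a)^q}2\Big)^p\le(1+2\mu a^2)^p\le1+4p\mu a^2,\qquad (1+a)^{pq}\ge1+pqa+\frac{p^2a^2}8 .$$
The first bound yields
$$\Gamma(P_{N+1},P'_N)\le n+\frac\mu{4p}\le n+\frac1{4096N^2}.$$

For $x,x'$ as in (15), put $a=(x+x')/2-\mathbf 1$. Then $\langle a,\mathbf 1\rangle=0$ and $\langle a,\sum_l(-1)^{l+1}v_l\rangle=\gamma/2$, so $\|a\|_2^2\ge\gamma^2/(8N)$. Convexity and the second bound yield
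$$\Gamma(x,x')\ge\sum_e(1+a_e)^{pq}\ge n+\frac1{2048N^2}.$$

The output therefore exceeds the minimum of $2^{-p}\|X\|_{q,p}^{pq}$ by at least $1/(4096N^2)$. That minimum is at most $3kN$. The ratio is thus at least $1+1/(12288kN^3)>(1+\varepsilon)^{pq}$, a contradiction.

### Part (b)

Take $n=3\cdot10^4N^5$ and $\zeta=1/(100N)$. The certificates of a pair span a space of dimension at most $2N$. So at most $2N(N/\zeta)^2=2\cdot10^4N^5$ standard basis vectors have a projection onto this space of norm greater than $\zeta/N$.

At the start of stage $i$, choose two unused basis vectors whose projections have norm at most $\zeta/N$. Subtract these projections to obtain vectors $a_i,a'_i$ orthogonal to all earlier certificates. Set
$$P_i=\mathbf 1+\tfrac18\Big(a_i+a'_i+\sum_{l<i}\alpha_la'_l\Big),$$
and answer the first query, with certificate $v$.

Now name the two vectors so that $|\langle v,a_i\rangle|\le|\langle v,a'_i\rangle|$. Choose $\alpha_i\in[0,2]$ with $(\alpha_i-1)a'_i-a_i\perp v$, and set
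$$P'_i=\mathbf 1-\tfrac12\sum_{l\le i}a'_l .$$
Define $P_{N+1}$ using $a_{N+1}=a'_{N+1}=0$. The required orthogonality follows from $P'_{i+1}-P'_i=-a'_{i+1}/2$ and
$$8(P_{i+1}-P_i)=a_{i+1}+a'_{i+1}+(\alpha_i-1)a'_i-a_i .$$

Replacing all $a_i,a'_i$ by their basis vectors changes each entry of these points by at most $\zeta$. So every row of $(P_{N+1},P'_N)$ is entrywise within $\zeta$ of $(1,1)$ or of some $(1+\alpha_i/8,\,1/2)$. Since $(5/4)^q+(1/2)^q\le2$ for $q\in[1,2]$, the optimal norm is at most
$$m^{1/p}\,2^{1/q}(1+\zeta)\le2^{1/q}(1+\zeta)^2 .$$

In (15), some $P_i$ has weight at least $1/N$. On the coordinate associated with $a_i$, we then have $x_e+x'_e\ge2+1/(8N)-2\zeta$. The norm of the output is therefore at least
$$2^{1/q}(1+5.25\zeta)>(1+2\zeta)\,2^{1/q}(1+\zeta)^2.$$
As $\varepsilon\le2\zeta$, this is a contradiction. ∎
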